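# Small eigenvalues on 1-forms under a lower Ricci bound: their number and their size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lott bounded the number of small eigenvalues of the Hodge Laplacian on 1-forms in a collapse with bounded sectional curvature. We prove the same sharp bound, $b_1(X)+n-\dim X$, assuming only a lower Ricci bound. We also show that, for bounded diameter, the first positive eigenvalue is at least $c\,\mathrm{vol}^{\max(2,n-3)}$, up to a logarithm when $n=5$. The exponent is optimal for every $n\ge3$. This proves a conjecture of Honda and Mondino. With bounded sectional curvature the exponent is $2$ in all dimensions, which answers a question of Jammes for 1-forms.

## 1. Introduction

For $n\ge2$, let $\mathcal M(n,D)$ be the class of closed connected Riemannian $n$-manifolds with $\mathrm{Ric}\ge-(n-1)$ and diameter at most $D$. Let $\lambda_{p,j}(M)$ be the $j$-th eigenvalue of the Hodge Laplacian on $p$-forms, counted with multiplicity and including zeros. Put
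$$v=\mathrm{vol}(M),\qquad \mu_j=\lambda_{1,\,b_1(M)+j}(M).$$
Thus $\mu_j$ is the $j$-th positive eigenvalue on 1-forms. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$ and $D$.

### Known results

Under bounds on the diameter and on $|\sec|$, Lott [Lo, Theorem 1.1] showed that $\lambda_{p,j}\to\infty$ uniformly as $j\to\infty$. In degree one he found the sharp number of eigenvalues that can be small [Lo, Theorem 3]: if $M$ collapses to $X$ and $\lambda_{1,j}\to0$, then
$$j\le b_1(X)+n-\dim X. \tag{1.1}$$
He remarked that, under a lower Ricci bound, heat kernel methods [Be] give only a weaker bound $j\le C(n,D)$. He also remarked that the Ricci analogue of his Theorem 1.1 is false, because Betti numbers can be arbitrarily large [An].

The best further results I know are the following.

* **Zero eigenvalues.** If $M_i\to X$ in $\mathcal M(n,D)$, Zamora [Za] proved that $b_1(M_i)\le b_1(X)+n-k$ for large $i$, where $k$ is the rectifiable dimension of $X$. This does not concern positive eigenvalues.
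* **Noncollapsed manifolds.** Given bounds on diameter and volume, $\mu_1$ is bounded below if $|\sec|$ is bounded (Colbois–Courtois [CC1]), or if $n\le4$ and $|\mathrm{Ric}|$ is bounded (Honda–Mondino [HM]). Honda and Mondino conjectured that a lower Ricci bound suffices in every dimension. The preprint [BMT] treats a lower Ricci bound together with a lower bound on the injectivity radius.
* **Rates.** With $|\sec|$ bounded, $\mu_1\ge cv^2$ is known for circle bundles [CC2] and principal torus bundles [Ja] collapsing to a fixed smooth base. The constant depends on the base. Jammes [Ja] asked whether this bound holds more generally. The general estimate claimed in [CT] is affected by an error; see [Ma, Ja].

### New results

Below, $\dim X$ is the upper Minkowski dimension, and $b_1(X)$ is the rank of $H_1(X;\mathbb Z)$.

**Theorem A.** *Let $M_i\in\mathcal M(n,D)$ converge to $X$ in the Gromov–Hausdorff sense. If $\lambda_{1,j}(M_i)\to0$, then*
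$$j\le b_1(X)+n-\dim X .$$
*More precisely, if $a=j-b_1(X)>0$, then for every $r\le 1$ the space $X$ is covered by at most $Cr^{a-n}$ balls of radius $r$.*

So (1.1) holds with no bound on sectional curvature. Equality holds for the product of a closed manifold with a shrinking flat torus. Theorem A also strengthens Zamora's inequality, since $\dim X\ge\dim_HX\ge k$ and Ricci limit spaces can have $\dim_HX>k$ [PW].

**Theorem B.** *Let $M\in\mathcal M(n,D)$. Then $\mu_{n+1}\ge c$, and for $1\le j\le n$,*
$$
\mu_j\ \ge\ c\cdot\begin{cases}
v^{2/j}, & n-j\le3,\\
v^{2/j}\,\log^{-2}(2+1/v), & n-j=4,\\
v^{(n-j-2)/j}, & n-j\ge5.
\end{cases}
$$

The case $j=1$ proves the Honda–Mondino conjecture. Section 5 shows that the bound on $\mu_1$ is optimal up to the constant for $n=3,4$ and for all $n\ge6$, even under two-sided Ricci bounds. For $n=5$ it is optimal up to the logarithm.

**Theorem C.** *Suppose that $M\in\mathcal M(n,D)$ has curvature operator $\ge-1$. Then*
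$$\mu_1\mu_2\cdots\mu_j\ge c\,v^2\qquad(1\le j\le n).$$

After rescaling, this applies to Lott's whole class. It gives $\mu_1\ge cv^2$ there, with no assumption on the limit space or on the structure of the collapse.

**Corollary D.** *Let $M\in\mathcal M(n,D)$. Then $\mu_j\ge cj^{2/n}$ for all $j>n$. If $n\le4$, then in every degree $p$,*
$$\lambda_{p,\,b_p(M)+1}\ge cv^2,\qquad \lambda_{p,\,b_p(M)+j}\ge c\,j^{2/n}\quad(j>2n).$$

The paper concerns lower bounds only. It does not treat general degrees when $n\ge5$, and I do not know whether the logarithm in Theorem B is needed.

### Method

Closed 1-forms define an abelian cover, on which one can use volume comparison. Eigenforms with small positive eigenvalue are not closed. We use them instead to define a connection on $M\times\mathbb T^a$. The total space need not have a uniform Ricci bound. However, after smoothing along the fibres, its horizontal heat flow satisfies the entropy inequality of an $n$-dimensional space. This replaces volume comparison.

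The proof adapts several known ideas:

* Bakry–Émery calculus [BGL] and the log-Harnack argument [Wa];
* the magnetic Bochner formula (see [ELMP]) and Shigekawa's description of magnetic zero modes [Sh];
* Ruzsa's covering argument [Ru];
* the Gromov–Milman growth argument [GM].

## 2. Standard facts and the key estimate

Let $M\in\mathcal M(n,D)$ and $m=\mathrm{vol}/v$. Norms on $M$ are taken with respect to $m$. Let $P_t=e^{t\Delta}$ be the heat semigroup on functions, with kernel $p_t$ relative to $m$. We use three standard facts.

**(F1)** (Bishop–Gromov.) We have $v\le C$, and $m(B(x,R))\le C(R/r)^n\,m(B(x,r))$ for $0<r\le R$. In particular $m(B(x,r))\ge cr^n$ for $r\le1$.

**(F2)** (Li–Yau [LY]; see also [Be].) For $0<t\le1$,
$$p_t(x,y)\le \frac{C}{m(B(x,\sqrt t))},\qquad \int\frac{|\nabla_yp_t(x,y)|^2}{p_t(x,y)}\,dm(y)\le\frac Ct .$$
The first positive eigenvalue on functions is at least some $c_*=c_*(n,D)\in(0,1]$.

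**(F3)** (Bochner's formula and Kato's inequality [Be].) An eigen-1-form with eigenvalue at most $1$ satisfies $\|\omega\|_\infty\le C\|\omega\|_2$. The same holds for 2-forms if the curvature operator is $\ge-1$. Also $\sum_je^{-t\lambda_{1,j}}\le Ct^{-n/2}$ for $t\le1$.

By (F2), an eigen-1-form with eigenvalue less than $c_*$ is coclosed. If the eigenvalue is also positive, the form is coexact.

Call a closed 1-form *integral* if its periods lie in $2\pi\mathbb Z$. All the theorems follow from the next estimate.

**Proposition 1.** *There is $\varepsilon=\varepsilon(n,D)>0$ with the following property. Let $1\le a\le n+1$. Let $\omega^1,\dots,\omega^a$ be smooth 1-forms on $M\in\mathcal M(n,D)$ with $|\omega^\alpha|\le C_*$, and let $L_1,\dots,L_a$ be positive integers. Put*
$$V=\sum_\alpha L_\alpha\big(|d\omega^\alpha|+|\delta d\omega^\alpha|\big),\qquad \omega_\xi=\sum_\alpha\xi_\alpha\omega^\alpha .$$
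*Assume that*

*(i) $\int_0^1\|P_tV\|_\infty\,dt\le\varepsilon$;*

*(ii) $\|\omega_\xi-\eta\|_2\ge1$ for every integral $\eta$ and every $\xi\in\mathbb Z^a\setminus\{0\}$ with $|\xi_\alpha|\le L_\alpha$ for all $\alpha$.*

*Then for all $x\in M$ and $0<r\le1$,*
$$m(B(x,r))\prod_{\alpha}\big(r+L_\alpha^{-1}\big)\ \ge\ c(n,D,C_*)\,r^n. \tag{2.1}$$

Letting $r\to0$ in (2.1) gives
$$v\,L_1\cdots L_a\le C. \tag{2.2}$$

## 3. Proof of Proposition 1

### 3.1. The torus bundle

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and write $|s|$ for the distance from $s\in\mathbb T$ to $0$. Tori carry their Haar probability measures. Let $N=M\times\mathbb T^a$, with the product probability measure $\nu$.

For tensors on $M$ depending on $\theta\in\mathbb T^a$, set $\partial_\alpha=\partial/\partial\theta_\alpha$ and
$$\hat\nabla=\nabla+\sum_\alpha\omega^\alpha\otimes\partial_\alpha,\qquad \mathcal L=\operatorname{tr}\hat\nabla^2,\qquad \Box=\mathcal L-\partial_t .$$
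On functions, $\mathcal L$ is a degenerate elliptic operator with no zeroth-order term. So the weak parabolic maximum principle holds. The operator commutes with translations in $\theta$, and
$$\int f_1\,\mathcal Lf_2\,d\nu=-\int\langle\hat\nabla f_1,\hat\nabla f_2\rangle\, d\nu,\qquad \int\mathcal Lf\,d\theta=\Delta\int f\,d\theta .$$

Give $N$ the Riemannian metric $g+\sum_\alpha L_\alpha^2(d\theta_\alpha-\omega^\alpha)^2$, with distance $d_N$. The torus acts isometrically, and $N\to M$ is a Riemannian submersion. The squared gradient of a function is
$$\Gamma(f)=|\hat\nabla f|^2+\sum_\alpha L_\alpha^{-2}|\partial_\alpha f|^2 .$$

On functions, $[\hat\nabla_k,\hat\nabla_l]=\sum_\alpha(d\omega^\alpha)_{kl}\,\partial_\alpha$. Commuting derivatives gives
$$\mathcal L\hat\nabla f-\hat\nabla\mathcal Lf=\mathrm{Ric}(\hat\nabla f)+E(f), \tag{3.1}$$
where
$$E(f)=\sum_\alpha\Big(2\,d\omega^\alpha(\hat\nabla\partial_\alpha f,\cdot)-(\partial_\alpha f)\,\delta d\omega^\alpha\Big).$$
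For a tensor $Y$ and a positive function $u$, the product rule gives
$$\Box\frac{|Y|^2}{u}=\frac{2\langle\Box Y,Y\rangle}{u}-\frac{|Y|^2\,\Box u}{u^2}+2u\,\big|\hat\nabla(Y/u)\big|^2. \tag{3.2}$$

Let $\mathcal B$ denote the smooth functions or tensors that are trigonometric polynomials of degree at most $2L_\alpha$ in each $\theta_\alpha$. On the Fourier mode $e^{i\xi\cdot\theta}$, the operator $-\mathcal L$ acts on functions as the magnetic Laplacian
$$H_\xi=(d+i\omega_\xi)^*(d+i\omega_\xi).$$
Hence $\mathcal P_t=e^{t\mathcal L}$ is defined mode by mode on functions in $\mathcal B$, and it produces smooth solutions of $\Box f=0$. It is symmetric and preserves order. We apply it only to functions in $\mathcal B$.

### 3.2. Smoothing along the fibres

For an integer $L\ge1$, define a probability density on $\mathbb T$ by
$$k_L(s)=c_L\Big|\sum_{l=0}^{L-1}e^{-l/L+ils}\Big|^4=c_L\frac{|1-e^{-1+iLs}|^4}{|1-e^{-1/L+is}|^4}.$$
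It is even and has degree at most $2L$. It is comparable, with absolute constants, to $L(1+L|s|)^{-4}$.

Put $k(\theta)=\prod_\alpha k_{L_\alpha}(\theta_\alpha)$ and $K=k*k$, where $*$ is convolution in $\theta$. Then $k,K\in\mathcal B$, and
$$\int|\theta_\alpha|^2K\,d\theta\le CL_\alpha^{-2}. \tag{3.3}$$

Call a positive function $h$ on $\mathbb T^a$ *slow* if
$$h(\theta+se_\alpha)\le C_0(1+L_\alpha|s|)^4\,h(\theta)\quad\text{for all }\theta,\ s,\ \alpha .$$
Here $C_0$ is an absolute constant, chosen so that $k$ is slow. Translates and reciprocals of slow functions are slow. So is the convolution of $k$ with any positive function.

**Lemma 2.** *If $F\in\mathcal B$ and $h$ is slow, then at each point of $M$,*
$$\int|\partial_\alpha F|^2h\,d\theta\le CL_\alpha^2\int|F|^2h\,d\theta .$$
*If $u\in\mathcal B$ is slow on each fibre, then $|\partial_\alpha u|\le CL_\alpha u$. The constants are absolute.*

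*Proof.* Write $L=L_\alpha$. Fix $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-2,2]$, and put $G(s)=\sum_{l\in\mathbb Z} il\,\chi(l/L)e^{ils}$. Then
$$\partial_\alpha F(\theta)=\int G(s)F(\theta-se_\alpha)\,ds .$$
Poisson summation gives $|G(s)|\le CL^2(1+L|s|)^{-6}$. Hence $\int|G(s)|(1+L|s|)^4ds\le CL$, which proves the second claim. By Cauchy–Schwarz,
$$|\partial_\alpha F(\theta)|^2\le CL\int|G(s)|\,|F(\theta-se_\alpha)|^2ds .$$
Multiply by $h(\theta)$, integrate, and change variables to get the first claim. ∎

Apply Lemma 2 to $F=\hat\nabla f$ and use Cauchy–Schwarz. For every function $f\in\mathcal B$ and every slow $h$, this gives
$$2\int\big\langle\mathrm{Ric}(\hat\nabla f)+E(f),\hat\nabla f\big\rangle h\,d\theta\ \ge\ -C(n)(1+V)\int\Gamma(f)\,h\,d\theta. \tag{3.4}$$

Choose a smooth function $\tilde V$ with $V\le\tilde V\le V+\varepsilon$. Put
$$W=C_1(1+\tilde V),\qquad w(t)=\|P_tW\|_\infty,\qquad \tau=\frac1{32C_1}.$$
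Here $C_1=C_1(n)\ge n$ is large enough for the two uses of (3.4) below. Fix
$$\varepsilon=\min\Big\{\frac1{64C_1},\frac1{8D}\Big\}.$$
Then (i) gives
$$\int_0^\tau w(t)\,dt\le\frac1{16}. \tag{3.5}$$

### 3.3. A spectral gap on $N$

**Lemma 3.** *There is $\gamma=\gamma(n,D)>0$ such that $\int\Gamma(\varphi)\,d\nu\ge\gamma\operatorname{Var}_\nu(\varphi)$ for all Lipschitz functions $\varphi$ on $N$.*

*Proof.* Decompose $\varphi$ into Fourier modes. The mode $\xi=0$ is handled by (F2). If some $|\xi_\alpha|>L_\alpha$, the vertical part of $\Gamma$ gives the bound. For the remaining $\xi$ we must bound the lowest eigenvalue $\sigma$ of $H_\xi$ from below. We may assume $\sigma\le1$.

Let $H_\xi f=\sigma f$ with $\max|f|=1$, and put $Y=(d+i\omega_\xi)f$. Then $\|Y\|_2^2\le\sigma$. By (3.1) and Kato's inequality,
$$\Delta|Y|\ge-(n+2V)|Y|-V\ge-W|Y|-V$$
in the sense of distributions. Hence
$$|Y|\le P_\tau|Y|+\int_0^\tau P_t(W|Y|+V)\,dt\le C\sqrt\sigma+\tfrac1{16}\|Y\|_\infty+\varepsilon .$$
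Thus $\|Y\|_\infty\le C\sqrt\sigma+1/(4D)$.

So either $\sigma\ge c$, or $\|Y\|_\infty\le1/(2D)$. In the second case $|f|\ge1/2$ everywhere, because $|\nabla|f||\le|Y|$. Then $\eta=-d\arg f$ is integral, and $|Y|\ge|f|\,|\omega_\xi-\eta|$. By (ii), $\sigma\ge1/4$. ∎

### 3.4. A gradient estimate

**Lemma 4.** *For smooth $\varphi$ on $N$ and $0\le t\le\tau$,*
$$\Gamma\big(\mathcal P_t(K*\varphi)\big)\le2\,\mathcal P_t\big(K*\Gamma(\varphi)\big).$$

*Proof.* Let $\psi$ solve $\partial_t\psi=\Delta\psi+W\psi$ on $M$ with $\psi_0=1$. Duhamel's formula and (3.5) give $1\le\psi\le2$ on $[0,\tau]$.

Put $f_t=\mathcal P_t(k*\varphi)$. Apply (3.2) with denominator $\psi$ to $Y=\hat\nabla f$ and to each $Y=L_\alpha^{-1}\partial_\alpha f$. Since $\Box\psi=-W\psi$, summing gives
$$\psi\,\Box\frac{\Gamma(f)}{\psi}\ge2\big\langle\mathrm{Ric}(\hat\nabla f)+E(f),\hat\nabla f\big\rangle+W\,\Gamma(f).$$
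Convolve with $k$, and use (3.4) with $h$ a translate of $k$. This shows that $Z=(k*\Gamma(f))/\psi$ satisfies $\Box Z\ge0$.

By convexity, $Z_0\le K*\Gamma(\varphi)$. The maximum principle gives $Z_t\le\mathcal P_t(K*\Gamma(\varphi))$. Finally,
$$\Gamma\big(\mathcal P_t(K*\varphi)\big)=\Gamma(k*f_t)\le k*\Gamma(f_t)\le2Z_t .\qquad∎$$

### 3.5. Entropy grows at the $n$-dimensional rate

By monotonicity it suffices to prove (2.1) when $r^2\le\tau$. Fix such an $r$ and a point $x\in M$, and put $o=(x,0)\in N$. Choose a smooth positive probability density $f_0$ on $M$ with
$$\int d_N\big(o,(y,0)\big)^2f_0(y)\,dm(y)\le r^2. \tag{3.6}$$
Define
$$u_t=\mathcal P_t(f_0K)=k*\mathcal P_t(f_0k).$$
For every $t\ge0$, this is a positive probability density that lies in $\mathcal B$ and is slow on each fibre. Put
$$S(t)=-\int u_t\log u_t\,d\nu,\qquad I(t)=S'(t)=\int\frac{|\hat\nabla u_t|^2}{u_t}\,d\nu .$$
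None of the constants below depends on $x$, $r$ or $f_0$.

**Lemma 5.** *For $0<t\le\tau$ we have $I(t)\le(n+2)/t$ and*
$$S(\tau)-S(t)\le\frac n2\log\frac\tau t+C .$$

*Proof.* Define a function on $M$ by $J_t=\int(|\hat\nabla u_t|^2/u_t+u_t)\,d\theta$, and put $e(t)=\int WJ_t\,dm$.

Apply (3.2) with $Y=\hat\nabla u$, and note that $|\hat\nabla^2\log u|^2\ge(\mathcal L\log u)^2/n$. Integrate in $\theta$ and use (3.4) with $h=1/u$. By Lemma 2, $\Gamma(u)/u\le|\hat\nabla u|^2/u+C(n)u$. Therefore
$$(\Delta-\partial_t)J\ge\frac2n\int u\,(\mathcal L\log u)^2d\theta-WJ. \tag{3.7}$$
Integrate over $M$. Since $\int u\,\mathcal L\log u\,d\nu=-I$, we obtain $I'\le-\frac2nI^2+e$. Hence
$$(t^2I)'\le2tI-\tfrac2n(tI)^2+t^2e\le\tfrac n2+t^2e,$$
and so
$$I(t)\le\frac n{2t}+\frac1{t^2}\int_0^ts^2e(s)\,ds. \tag{3.8}$$

Inequality (3.7) also gives
$$J_t\le P_{t/2}J_{t/2}+\int_{t/2}^tP_{t-s}(WJ_s)\,ds .$$
Multiply by $W$, integrate, and use the symmetry of $P_t$:
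$$e(t)\le w(t/2)\big(I(t/2)+1\big)+\int_{t/2}^tw(t-s)\,e(s)\,ds. \tag{3.9}$$

Put $\beta=\sup_{t\le\tau}t(I(t)+1)$ and $\Theta=\int_0^\tau te(t)\,dt$. Both are finite, because $u$ is smooth and positive up to $t=0$. Multiply (3.9) by $t$ and integrate over $[0,\tau]$. Using (3.5), and $t\le2s$ in the last term, we get $\Theta\le\beta/4+\Theta/8$. Thus $\Theta\le\beta/2$.

On the other hand, (3.8) gives $\beta\le n/2+1+\Theta$. So $\beta\le n+2$, which is the first claim. Integrating (3.8) from $t$ to $\tau$ gives $S(\tau)-S(t)\le\frac n2\log(\tau/t)+\Theta$, which is the second. ∎

Let $\rho\ge0$ be a Lipschitz function on $N$. Then
$$\frac d{dt}\int\rho^2u_t\,d\nu=-2\int\rho\,\langle\hat\nabla\rho,\hat\nabla u_t\rangle\, d\nu\le2\|\hat\nabla\rho\|_\infty\Big(\int\rho^2u_t\,d\nu\Big)^{1/2}I(t)^{1/2}.$$
By Lemma 5, for $t\le\tau$,
$$\Big(\int\rho^2u_t\,d\nu\Big)^{1/2}\le\Big(\int\rho^2u_0\,d\nu\Big)^{1/2}+C\|\hat\nabla\rho\|_\infty\sqrt t. \tag{3.10}$$
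We also record Gibbs' inequality, a consequence of Jensen's inequality. For continuous $\Phi$,
$$S(t)\le\int\Phi\,u_t\,d\nu+\log\int e^{-\Phi}d\nu. \tag{3.11}$$

### 3.6. The entropy at time $\tau$ is bounded below

Write $S=S(\tau)$. Let $\mathcal V(R)$ be the $\nu$-measure of the closed ball of radius $R$ about $o$ in $N$.

**Lemma 6.** *There are $C_2\geq1$ and an integer $R_0\ge1$, depending only on $n$ and $D$, such that*
$$\mathcal V(R)\le e^{S+C_2(1+R^2)}\quad\text{for all }R>0,\qquad\text{and}\qquad\mathcal V(R_0)\ge c\,e^S .$$

*Proof.* For $0\le s\le\tau$, put $\varphi_s=\log u_{2\tau-s}$ and $F_s=\mathcal P_s(K*\varphi_s)$. We have $(\partial_s+\mathcal L)\varphi_s=-|\hat\nabla\varphi_s|^2$. By Lemma 2, $\Gamma(\varphi_s)\le|\hat\nabla\varphi_s|^2+C$. Lemma 4 now gives
$$\partial_sF_s=-\mathcal P_s\big(K*|\hat\nabla\varphi_s|^2\big)\le-\tfrac12\Gamma(F_s)+C .$$
Differentiate $F_s$ along a minimizing geodesic from $z'$ to $z$, parametrized by $s\in[0,\tau]$. The derivative is at most $d_N(z,z')^2/(2\tau^2)+C$. Hence
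$$F_\tau(z)\le F_0(z')+C\big(1+d_N(z,z')^2\big). \tag{3.12}$$

By Jensen's inequality, $F_0\le\log(K*u_{2\tau})$. Since $K*u_{2\tau}$ is a probability density, there is a point $z'$ with $d_N(o,z')\le R$ and $F_0(z')\le-\log\mathcal V(R)$. Because $\mathcal P_\tau$ is symmetric and $k$ is even,
$$\int F_\tau(y,0)f_0(y)\,dm(y)=\int f_0k\;\mathcal P_\tau(k*\log u_\tau)\,d\nu=\int u_\tau\log u_\tau\,d\nu=-S .$$
Take $z=(y,0)$ in (3.12) and integrate against $f_0\,dm$. With (3.6), this gives the first claim.

For the second claim, let $\rho=d_N(o,\cdot)$. Then
$$\rho(y,\theta)\le d_N(o,(y,0))+\sum_\alpha L_\alpha|\theta_\alpha| .$$
So (3.3), (3.6) and (3.10) give $\int\rho^2u_\tau\,d\nu\le C$. Use (3.11) with $\Phi=5C_2\rho^2$, and apply the first claim to each shell $\{l<\rho\le l+1\}$. For every integer $R_0\ge1$ this yields
$$e^S\le C\Big(\mathcal V(R_0)+e^S\sum_{l\ge R_0}e^{C_2(1-l^2)}\Big),$$
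with $C$ independent of $R_0$. For large $R_0$ the last term is absorbed into the left side. ∎

**Lemma 7.** $S\ge-C$.

*Proof.* We first show that $\mathcal V$ grows polynomially. Let
$$A_R=\{\theta\in\mathbb T^a: d_N(o,(x,\theta))\le R\}.$$
These sets are symmetric, contain $0$, and satisfy $A_R+A_{R'}\subset A_{R+R'}$.

Let $y\in M$. Lifting a minimizing geodesic horizontally gives $\theta_y\in\mathbb T^a$ such that $d_N((y,\theta),(x,\theta+\theta_y))\le D$ for all $\theta$. Writing $|\cdot|$ for Haar measure, we obtain
$$|A_{R-D}|\le\mathcal V(R)\le|A_{R+D}| .$$

Put $A=A_{R_0+2D}$, and write $lA$ for the $l$-fold sumset. Cut a geodesic of length at most $l$ into $l$ equal pieces, and join each division point to the fibre over $x$. This shows $A_l\subset lA$.

By Lemma 6, $|A|\ge ce^S$ and $|4A|\le Ce^S$. Choose a maximal set $Q\subset3A$ such that the translates $q+A$, $q\in Q$, are disjoint. Then $\#Q\le C$ and $3A\subset Q+2A$. By induction, $(l+2)A\subset lQ+2A$. Since the torus is abelian, $\#(lQ)\le(l+1)^{\#Q}$. Therefore
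$$\mathcal V(R)\le C(1+R)^Ce^S. \tag{3.13}$$

Now suppose $\mathcal V(R+1)\le1/2$. The function $\min\{1,(R+1-d_N(o,\cdot))_+\}$ has variance at least $\mathcal V(R)/2$ and energy at most $\mathcal V(R+1)-\mathcal V(R)$. By Lemma 3,
$$\mathcal V(R+1)\ge(1+\gamma/2)\,\mathcal V(R).$$
So if $\mathcal V(R_0+l)\le1/2$, then
$$c\,e^S(1+\gamma/2)^l\le\mathcal V(R_0+l)\le C(1+l)^Ce^S .$$
This is impossible for some $l=l(n,D)$. For that $l$ we have $\mathcal V(R_0+l)>1/2$, and (3.13) gives $e^S\ge c$. ∎

### 3.7. Conclusion

Lemmas 5 and 7 give
$$S(r^2)\ge n\log r-C .$$
For an upper bound, put $r_\alpha=r+L_\alpha^{-1}$ and
$$\Phi(y,\theta)=\frac{d_M(x,y)^2}{r^2}+\sum_\alpha\frac{|\theta_\alpha|^2}{r_\alpha^2}.$$
Almost everywhere, $\big|\hat\nabla|\theta_\alpha|\big|=|\omega^\alpha|\le C_*$. So (3.3), (3.6) and (3.10) give $\int\Phi\,u_{r^2}\,d\nu\le C(n,D,C_*)$. By (F1),
$$\int e^{-\Phi}d\nu\le C\,m(B(x,r))\prod_\alpha r_\alpha .$$
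Now (3.11) yields
$$n\log r-C\le S(r^2)\le C(n,D,C_*)+\log\Big(m(B(x,r))\prod_\alpha r_\alpha\Big).$$
This is (2.1). ∎

## 4. Proofs of the theorems

We apply Proposition 1 to orthonormal eigenforms with eigenvalues at most $1$. By (F3) we may take $C_*=C(n,D)$. Put $\underline m(s)=\inf_xm(B(x,s))$.

**Lemma 8.** *Let $\omega$ be a coclosed eigen-1-form with eigenvalue $\lambda\le1$ and $\|\omega\|_2=1$. For $0<r_0\le1$,*
$$\int_0^1\big\|P_t(|d\omega|+|\delta d\omega|)\big\|_\infty dt\le Cr_0+C\sqrt\lambda\,\Big(1+\int_{r_0}^1\frac{s\,ds}{\sqrt{\underline m(s)}}\Big).$$

*Proof.* We have $|\delta d\omega|=\lambda|\omega|\le C\lambda$. Fix $x$ and $t\le1$. Write $p=p_t(x,\cdot)$ and $q=\int|d\omega|^2p\,dm$, so that $P_t|d\omega|(x)\le\sqrt q$.

Since $\|d\omega\|_2^2=\lambda$, (F2) gives $q\le C\lambda/\underline m(\sqrt t)$. Integration by parts, (F2) and (F3) also give
$$q=\int\big\langle\omega,\;p\,\delta d\omega-\iota_{\nabla p}d\omega\big\rangle\,dm\le C+C\sqrt{q/t}.$$
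Hence $q\le C/t$. Use this bound for $t\le r_0^2$ and the previous one for $t\ge r_0^2$. ∎

### Proof of Theorem B

Let $1\le a\le n+1$, $\lambda=\mu_a$ and $d=n-a$. Since $v\le C$, we may assume $\lambda<c_*$. Take orthonormal eigenforms $\omega^1,\dots,\omega^a$ for $\mu_1,\dots,\mu_a$. They are coexact, hence orthogonal to all closed forms. So (ii) holds for every choice of the $L_\alpha$.

Consider the statement
$$(*_L)\qquad \underline m(r)\ge c_0\,r^n(r+L^{-1})^{-a}\quad\text{for all }0<r\le1 .$$
Choose $c_0=c_0(n,D)$ no larger than the constant in (2.1), and so small that $(*_1)$ follows from (F1). Letting $r\to0$ shows that $(*_L)$ implies
$$L\le Cv^{-1/a}. \tag{4.1}$$
So there is a largest power of two, $L\ge1$, for which $(*_L)$ holds.

Since $(*_{2L})$ fails, hypothesis (i) must fail for $L_1=\dots=L_a=2L$. By Lemma 8, for every $r_0\in(0,1]$,
$$\varepsilon\le CLr_0+CL\sqrt\lambda\,\Big(1+\int_{r_0}^1\frac{s\,ds}{\sqrt{\underline m(s)}}\Big).$$
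Take $r_0=c_1/L$, where $c_1=c_1(n,D)\le1$ makes the first term at most $\varepsilon/2$. For $r_0\le s\le1$, statement $(*_L)$ gives $\underline m(s)\ge cs^d$. Thus
$$c\le L\sqrt\lambda\,\Big(1+\int_{c_1/L}^1s^{1-d/2}ds\Big).$$
Evaluating the integral,
$$\lambda\ge c\cdot\begin{cases}L^{-2},&d\le3,\\ L^{-2}\log^{-2}(2L),&d=4,\\ L^{-(d-2)},&d\ge5.\end{cases}$$
For $a\le n$, insert (4.1) to get the stated bounds. For $a=n+1$, take $r=1/L$ in $(*_L)$. This gives $1\ge c_02^{-a}L$. So $L\le C$, and $\lambda\ge c$. ∎

### Proof of Theorem C

Let $\kappa=\kappa(n,D)<c_*$ be small, and let $a$ be the number of indices $j$ with $\mu_j\le\kappa$. By Theorem B we can choose $\kappa$ so that $a\le n$. If $a=0$, the claim follows from $v\le C$.

Otherwise, take orthonormal eigenforms $\omega^\alpha$ for $\mu_1,\dots,\mu_a$, and put $L_\alpha=\lfloor(\kappa/\mu_\alpha)^{1/2}\rfloor$. These forms are coexact, so (ii) holds. Each $d\omega^\alpha$ is an eigen-2-form, so (F3) gives $|d\omega^\alpha|\le C\sqrt{\mu_\alpha}$. Hence $V\le C\sqrt\kappa$, and (i) holds for small $\kappa$.

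By (2.2), $\mu_1\cdots\mu_a\ge cv^2$. For $j<a$, the omitted factors are at most $1$. For $a<j\le n$, the added factors are at least $\kappa$. ∎

### Proof of Theorem A

Put $b=b_1(X)$. By (F1), $\dim X\le n$, so we may assume $j>b$.

Let $\Lambda_i$ be the lattice of integral harmonic 1-forms on $M_i$. Let $R_i$ be the least $R$ such that $\Lambda_i$ contains $b+1$ linearly independent elements of $L^2$-norm at most $R$. Set $R_i=\infty$ if there is no such $R$.

*Step 1: $R_i\to\infty$.* Suppose not. Along a subsequence there are $b+1$ independent elements of $\Lambda_i$ that are bounded in $L^2$. By (F3) they are bounded in $L^\infty$. Integrating them gives uniformly Lipschitz maps $\phi_i:M_i\to\mathbb T^{b+1}$. By de Rham's theorem, the image of $(\phi_i)_*$ on $H_1$ has rank $b+1$. A subsequence of the $\phi_i$ converges to a Lipschitz map $\phi:X\to\mathbb T^{b+1}$.

We transfer loops as in [SW]. For large $i$, take any loop in $M_i$ and choose finely spaced points on it. Move these points to $X$ by the Gromov–Hausdorff approximation, and join them by minimizing geodesics. The images of the two loops in $\mathbb T^{b+1}$ are uniformly close, hence homotopic. So the image of $\phi_*$ on $H_1$ has rank $b+1$. This contradicts $b=b_1(X)$.

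*Step 2: applying Proposition 1.* Let $E_i$ be the span of the elements of $\Lambda_i$ of norm less than $R_i$. Then $\dim E_i\le b$. Choose an orthonormal eigenbasis of 1-forms, ordered by eigenvalue, that begins with a basis of $E_i$.

Put $a=\min\{j-b,n+1\}$. Let $\omega^1,\dots,\omega^a$ be the basis elements numbered $b+1,\dots,b+a$. They are orthogonal to $E_i$. Their eigenvalues tend to zero, so they are coclosed for large $i$.

Fix $r\in(0,1]$ and an integer $L\ge1/r$, and take all $L_\alpha=L$. Apply Lemma 8 with $\underline m(s)\ge cs^n$, choosing first $r_0$ small and then $i$ large. This gives (i).

To check (ii), let $\eta$ be integral, with harmonic part $\eta_0\in\Lambda_i$. Since $\omega_\xi-\eta_0$ is coclosed,
$$\|\omega_\xi-\eta\|_2\ge\|\omega_\xi-\eta_0\|_2 .$$
If $\eta_0\in E_i$, the right side is at least $|\xi|\ge1$. Otherwise it is at least $R_i-aL$, which exceeds $1$ for large $i$.

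Proposition 1 now shows that, for large $i$, every $r$-ball in $M_i$ has normalized measure at least $cr^{n-a}$. So every $3r$-separated subset of $X$ has at most $Cr^{a-n}$ points, with $C$ independent of $r$. Letting $r\to0$ rules out $a=n+1$. Hence $a=j-b$. The covering bound follows, and it gives $\dim X\le n-a$. ∎

### Proof of Corollary D

The trace bound in (F3) gives $j\le C\max\{1,\mu_j\}^{n/2}$. Together with $\mu_{n+1}\ge c$, this yields $\mu_j\ge cj^{2/n}$ for $j>n$.

Let $n\le4$. If $M$ is not orientable, its orientation cover lies in $\mathcal M(n,4D)$, and the spectrum of the cover contains that of $M$. So we may assume $M$ is oriented. By the Hodge decomposition and the Hodge star, the positive spectrum in any degree is contained, with multiplicity, in two copies of the positive spectrum on 1-forms. Thus $\lambda_{p,b_p(M)+j}\ge\mu_{\lceil j/2\rceil}$. Both claims now follow from Theorem B and the first part. ∎

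## 5. Sharpness

**The exponent 2.** Consider the Berger sphere with Hopf fibres of length $2\pi\ell$, where $\ell\le1$. It has bounded curvature and diameter, volume comparable to $\ell$, and the eigenvalue $4\ell^2$ on 1-forms [CC1]. Products with a fixed flat torus give $\mu_1\le Cv^2$ for all $n\ge3$. Products of $j$ Berger spheres and a torus show that Theorem C is sharp whenever $3j\le n$.

**The exponent $n-3$.** We use a compact version of the Riemannian Schwarzschild metric, in the spirit of [An]. Let $n\ge4$, $q=n-2$ and $0<\ell\le1/2$. Put $s_0=\arcsin\ell$. On $[s_0,\pi-s_0]$ set
$$h=\sin s,\qquad U=1-(\ell/h)^{q-1},\qquad g_\ell=\frac{ds^2}{U}+U\,d\phi^2+h^2g_{S^q}.$$
Give $\phi$ the period $4\pi/U'(s_0)=4\pi\tan s_0/(q-1)$. The circle then closes smoothly at both ends, so $g_\ell$ is a metric on $S^2\times S^{n-2}$. Its diameter is bounded, because $U\ge1-\ell/h$. Its volume is comparable to $\ell$.

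We have $h^qU'=(q-1)\ell^{q-1}h'$. The warped product formulas give the following Ricci eigenvalues in the $\phi$, $s$ and $S^q$ directions:
$$\mathrm{Ric}_\phi=-\frac{(h^qU')'}{2h^q}=\frac{q-1}2(1-U),\qquad \mathrm{Ric}_s=\mathrm{Ric}_\phi+qU,$$
$$\mathrm{Ric}_{S^q}=U-\frac{U'h'}h+(q-1)\frac{1-Uh'^2}{h^2}=U+q-1 .$$
So $0<\mathrm{Ric}\le n-2$.

The form $\omega=U\,d\phi$ is dual to the Killing field $\partial_\phi$, so it is smooth and coclosed. It satisfies $|\omega|^2=U$ and $|d\omega|^2=U'^2$. Since $b_1=0$,
$$\mu_1\le\frac{\int U'^2h^q\,ds}{\int Uh^q\,ds}\le C\ell^{2q-2}\int_\ell^1h^{-q}\,dh\le C\ell^{q-1}\le Cv^{n-3}.$$
Thus the bound on $\mu_1$ in Theorem B is sharp for $n\ge6$. In these dimensions Theorem C fails if its curvature hypothesis is replaced by a two-sided Ricci bound.
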